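\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\FF}{{\mathbb F}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\WW}{{\mathbb W}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\oS}{\overline{S}}
\newcommand{\oZ}{\overline{Z}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\GL}{{\rm GL}}

\begin{document}

\title[Shimura varieties with the same local type]{On Shimura varieties with the same local type at $p$: correspondences and the growth of coherent cohomology}
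\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Take two Shimura varieties of Hodge type with good reduction at an odd prime $p$ and with the same local datum at $p$. Their groups may be unrelated at the other primes. We prove that, as the weight grows, their coherent cohomology groups modulo $p^m$ have asymptotically proportional lengths, in each degree separately and uniformly in the automorphic bundle. Thus the growth of the spaces of mod $p$ automorphic forms, liftable or not, and of the $p$-torsion in coherent cohomology, is the volume times a local term. The proof constructs correspondences between the two special fibers along which the $p$-divisible groups have isomorphic $p^m$-torsion, outside a divisor of arbitrarily small relative degree. We deduce a product formula over the primes above $p$.
\end{abstract}

\tableofcontents

\section{Introduction}

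Let $p$ be an odd prime. Put $k=\overline{\FF}_p$, $\WW=\WW(k)$ and $\WW_m=\WW/p^m\WW$. We work with Shimura data $(G,X)$ and levels $K=K_pK^p$ subject to three conditions:

\begin{itemize}
\item[i.] $K_p$ is the group of $\ZZ_p$-points of a reductive model $G_{\ZZ_p}$;
\item[ii.] a Hodge embedding of $(G,X)$ is given, and it extends to a closed immersion $G_{\ZZ_p}\subset{\rm GSp}(V)$ for a self-dual $\ZZ_p$-lattice $V$;
\item[iii.] $K^p$ is sufficiently small.
\end{itemize}

By a \emph{Shimura variety} $S$ we mean a connected component of the integral canonical model of \cite{K1}, base changed to $\WW$. It comes with a smooth projective toroidal compactification $\oS$, as in \cite{MP}, and a semiabelian scheme $A$ over $\oS$. We also allow finite products of such varieties, with the product group and the direct sum of the lattices.

A \emph{local type} is a triple $(H,\Lambda,\mu)$, where $\Lambda$ is a finite free $\ZZ_p$-module, $H\subset\GL(\Lambda)$ is a closed reductive subgroup scheme and $\mu$ is a non-central cocharacter of $H_\WW$ with weights $0$ and $1$. Let $P\subset H_\WW$ be the stabilizer of the weight $1$ part and put $d=\dim H-\dim P$. We say that $S$ \emph{has type} $(H,\Lambda,\mu)$ if $S$ has relative dimension $d$ and $\Lambda$ is identified with a direct summand of the $G_{\ZZ_p}$-module $V$, in such a way that $G_{\ZZ_p}$ maps onto $H$ and the Hodge cocharacter maps to a conjugate of $\mu$.

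Every $S$ of positive dimension has a type, with $\Lambda=V$, and very different varieties can share one. For example, all GSpin varieties attached to quadratic lattices of signature $(n,2)$ that are self-dual and isomorphic over $\ZZ_p$ have a common type. So do all unitary varieties of signature $(a,b)$ at one real place and definite at the others, over all CM fields in which $p$ splits completely. Some of the latter are compact and some are not.

If $S$ has type $(H,\Lambda,\mu)$, de Rham cohomology defines a $P$-torsor $\cP$ over $\oS$. A representation $\rho$ of $P_{\WW_m}$ on a finite free $\WW_m$-module gives an automorphic bundle $\cV(\rho)$ on $\oS_{\WW_m}$. We set
$$h^q(S,\rho):={\rm length}\ {\rm H}^q\bigl(\oS_{\WW_m},\cV(\rho)\bigr),\qquad v(S):=(\kappa^d)/d!,$$
where $\kappa$ is the logarithmic canonical bundle. The number $v(S)$ is positive; it is a normalized volume of $S$. We say that $\rho$ has \emph{degree $\leq t$} if its matrix coefficients are polynomials of degree $\leq t$ in the entries of $g$ and $g^{-1}$, for $g\in P\subset\GL(\Lambda)$. Then $h^q(S,\rho)=O(t^d\rk\rho)$; see Lemma \ref{lemma:bound}.

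Euler characteristics are governed by the proportionality theorem of Hirzebruch and Mumford \cite{Mu}. In characteristic $p$ they say little about the individual groups, even in large weight. On a Hilbert modular surface at an inert prime, for instance, the weight $(1,0)$ is a positive combination of the weights of the two partial Hasse invariants. So ${\rm H}^0$ in weight $(t,0)$ grows like $t^2$, while the Euler characteristic is $O(t)$. We ask what determines the size of such groups. The answer is the volume and the local type.

\begin{theorem}\label{thm:main}
Let $S_1$ and $S_2$ be Shimura varieties of the same type $(H,\Lambda,\mu)$. For every $m\geq1$ and $\varepsilon>0$ there is a $t_0$ such that
$$\left|\frac{h^q(S_1,\rho)}{v(S_1)}-\frac{h^q(S_2,\rho)}{v(S_2)}\right|\leq\varepsilon\, t^d\rk\rho$$
for all $q$, all $t\geq t_0$ and all representations $\rho$ of $P_{\WW_m}$ of degree $\leq t$.
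\end{theorem}

The prime $p$ is fixed and may be small, and $\rho$ is subject to no positivity or regularity condition. Simple modules, Weyl modules and Frobenius twists are all covered.

The idea that mod $p$ automorphic forms are controlled by the group at $p$ comes from the theory of $G$-zips. T.~Wedhorn and P.~Ziegler \cite{WZ} use the zip period map to prove proportionality for Chern numbers in characteristic $p$. F.~Andreatta \cite{A} proves that this map is smooth on $\oS_k$ and compares it with the Hodge--Tate period map. W.~Goldring and J.-S.~Koskivirta \cite{GK} conjecture that it determines the saturated cone of weights with ${\rm H}^0\neq0$; see \cite{DK,GK,Ko} for cases. The vanishing theorems of \cite{LS,Al} remove certain degrees for certain weights. Theorem \ref{thm:main} concerns the dimensions themselves, in all degrees and all weights. It is not a property of the zip period map alone: in Appendix II we show that it fails if $S_2$ is replaced by an arbitrary proper smooth cover of the stack of zips. We do not obtain a closed formula for the local term, nor a rate of convergence.

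\

The geometric input is that $S_1$ and $S_2$ are \emph{almost commensurable} modulo $p^m$.

\begin{theorem}\label{thm:corr}
Let $S_1$, $S_2$ and $m$ be as above. There are a projective $\WW_m$-scheme $Y$ over $\oS_1\times\oS_2$, an ample line bundle $L$ and an effective Cartier divisor $\Delta$ on $Y$, and an isomorphism $\theta$ between the pull-backs of $\cP_1$ and $\cP_2$ to $Y\setminus\Delta$, with the following property. For every $\varepsilon>0$ there is a closed subscheme $\Gamma\subset Y$ such that:
\begin{itemize}
\item[a.] $\Gamma$ is irreducible of dimension $d$, has no embedded points, and is flat over $\WW_m$ at its generic point, which lies outside $\Delta$;
\item[b.] $\Gamma_k\to\oS_{1,k}$ is surjective and $(\Delta\cdot L^{d-1}\cdot\Gamma_k)\leq\varepsilon\deg(\Gamma_k/\oS_{1,k})$.
\end{itemize}
\end{theorem}

The correspondences of L.~Xiao and X.~Zhu \cite{XZ} between different Shimura varieties are made of isogenies, and require groups that agree over the finite adeles. Ours are made of isomorphisms between the $p^m$-torsion of abelian varieties which need not be isogenous.

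Here is how they arise. For $n\gg m$, glue the two abelian schemes along an isomorphism between their $p^n$-torsion, as in \cite{FK}. The Hodge bundle $\beta_n$ of the result is nef. By the properties of the degree of L.~Fargues \cite{F}, it exceeds the sum of the two Hodge bundles by at least $(n/m)\Delta$. Its intersection numbers are bounded above by those in characteristic $0$, which are $O(p^{n\dim H})$. One of them is bounded below by a multiple of $p^{n\dim H}$, because a $p$-divisible group in the minimal Ekedahl--Oort stratum has that many automorphisms modulo $p^n$. So $d$ general sections of a power of $\beta_n$ cut out a cycle that meets $\Delta$ in proportion $O(1/n)$.

\

We give two consequences. Choose a Borel subgroup $B\subset P$ of $H_\WW$ and a norm on its character group. Put $N=\dim H-\dim B$, and write $\cV(\lambda)$ for the bundle attached to ${\rm Ind}_B^P\lambda$.

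\begin{corollary}\label{cor:forms}
Fix $q\geq 0$ and $j\geq1$. Let $\alpha(S,\lambda)$ denote either $\dim_k{\rm H}^q(\oS_k,\cV(\lambda))$, or the number of cyclic factors isomorphic to $\WW_j$ in ${\rm H}^q(\oS,\cV(\lambda))$. If $S_1$ and $S_2$ have the same type, then
$$\frac{\alpha(S_1,\lambda)}{v(S_1)}=\frac{\alpha(S_2,\lambda)}{v(S_2)}+o\bigl(\|\lambda\|^N\bigr)\qquad\text{as }\|\lambda\|\to\infty.$$
\end{corollary}

\begin{corollary}\label{cor:product}
Suppose that the type of $S$ is the product of the types of $S_1,\ldots,S_r$. For $\rho=\rho_1\boxtimes\cdots\boxtimes\rho_r$, with each $\rho_i$ a representation over $k$ of degree $\leq t$, we have
$$\frac{h^q(S,\rho)}{v(S)}=\sum_{q_1+\cdots+q_r=q}\ \prod_{i=1}^r\frac{h^{q_i}(S_i,\rho_i)}{v(S_i)}+o(t^d)\rk\rho.$$
\end{corollary}

This applies, for example, to a unitary Shimura variety for a CM extension $F/F^+$ such that the primes of $F^+$ above $p$ are unramified over $\QQ$ and split in $F$. There is one factor for each prime $\mathfrak p\mid p$ that carries an indefinite signature. It is the unitary variety with the signatures of $S$ at the embeddings inducing $\mathfrak p$, and definite at the others. Thus the mod $p$ cohomology of an irreducible Shimura variety satisfies, asymptotically, a K\"unneth formula over the primes above $p$.

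\section{Shimura varieties of a given type}\label{sec:type}

Let $S$ have type $(H,\Lambda,\mu)$. Our convention is that the realizations of $V$ are the first cohomology groups of $A$. We write $\DD$ for the contravariant Dieudonn\'e functor of \cite{BBM}. From now on $K$ denotes a finite extension of $\WW[1/p]$.

Let $e$ be the $G_{\ZZ_p}$-invariant projector of $V$ onto $\Lambda$, and fix tensors $(s_\alpha)$ of $\Lambda$ whose stabilizer is $H$. Invariant tensors of $V$ have \'etale realizations over $S[1/p]$, crystalline realizations over $S_k$, and de Rham realizations in the canonical extension ${\rm H}^1_{\rm dR}$ over $\oS$. At every $\cO_K$-point of $S$ these correspond under the comparison isomorphisms. See \cite[\S2.2, \S2.3]{K1}, \cite[\S5.6]{Mo} and \cite[\S4.3]{MP}.

By Tate's theorem, $e$ defines an idempotent of $A[p^\infty]$ over $S$. We call its image $\cG$. The dimension $a$ of $\cG$ is the multiplicity of the weight $1$ of $\mu$. Put $\cH:=e{\rm H}^1_{\rm dR}$, so that $\cH=\DD(\cG[p^n])$ over $S_{\WW_n}$. The torsor $\cP$ consists of the trivializations $\Lambda\otimes\cO\cong\cH$ that respect the tensors and the Hodge filtration.

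\subsection{The minimal Ekedahl--Oort stratum}

Since $G_{\ZZ_p}\to H$ is onto and $\dim S_k=d$, the roots of $G$ of non-zero weight for the Hodge cocharacter are exactly those of $H$, and the corresponding root groups map isomorphically. So the zip strata for $G$ and for $H$ have the same index set, and the Ekedahl--Oort stratum of $x\in S(k)$ is determined by $\cG_x[p]$ together with the crystalline tensors modulo $p$. We call $x$ \emph{minimal} if it lies in the stratum of dimension $0$.

The minimal points form a finite set \cite{Z}. This set is non-empty. Indeed, the stratum is non-empty on the full Shimura variety by \cite[Thm.~B]{SZ} (see also \cite[Cor.~1.3]{A}), and the prime-to-$p$ Hecke operators preserve it and permute the connected components transitively \cite[Lemma 2.2.5]{K1}.

\begin{proposition}\label{prop:minimal}
Let $S_1$ and $S_2$ have the same type and let $x_i\in S_i(k)$ be minimal. Let $\Theta$ be the set of isomorphisms $\cG_{1,x_1}\to\cG_{2,x_2}$ respecting the crystalline tensors.
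\begin{itemize}
\item[1.] There is a $c>0$ such that, for every $n$, the elements of $\Theta$ have at least $c\,p^{n\dim H}$ distinct restrictions to the $p^n$-torsion.
\item[2.] For each $\gamma\in\Theta$ there is an isomorphism $\widehat\cO_{S_1,x_1}\cong\widehat\cO_{S_2,x_2}$ over which $\gamma$ lifts to an isomorphism $\cG_1\to\cG_2$.
\end{itemize}
\end{proposition}

\begin{proof}
(1) Let $K_1$ be the kernel of $H(\WW)\to H(k)$. In a suitable tensor-preserving basis, Frobenius at a minimal point is $b\sigma$ with $b\in K_1b_0K_1$. Here $b_0$ represents the element of length zero attached to $\mu$ in the extended affine Weyl group; see \cite[Thm.~1.1]{Vi} and \cite[\S6]{Wo}. As $b_0\sigma$ normalizes an Iwahori subgroup containing $K_1$, Lang's theorem lets us take $b=b_0$. So $\Theta$ is a torsor under $J(\QQ_p)\cap H(\WW)$, where $J$ is the $\sigma$-centralizer of $b_0$. An element of length zero is basic, so $J$ is an inner form of $H_{\QQ_p}$. Hence this group is a compact $p$-adic Lie group of dimension $\dim H$, and the estimate follows.

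(2) By \cite[\S1.5, Prop.~2.3.5]{K1}, the completion of $S_i$ at $x_i$ is the completion of the unipotent subgroup of $G_i$ opposite to the Hodge filtration. Over it the Frobenius of $A_i[p^\infty]$ is that of $x_i$ multiplied by the universal point. This unipotent group maps isomorphically to its analogue in $H$. Applying $e$, we see that $\cG_i$ identifies the completion with Faltings' deformation space of $(\cG_{i,x_i},(s_\alpha))$. The latter is a closed formal subscheme of the deformation space of $\cG_{i,x_i}$ which depends only on the tensors \cite[Thm.~3.6]{Kim}. So it is respected by $\gamma$.
\end{proof}

\subsection{Torsion at the boundary}

\begin{lemma}\label{lemma:boundary}
Let $R$ be a complete noetherian normal local domain, flat over $\WW$, with residue field $k$. Let ${\rm Spec}(R)\to\oS$ be a morphism such that the inverse image $U$ of $S$ is non-empty and $A[p^n]$ is constant over ${\rm Frac}(R)$. Then $\cG[p^n]_U$ extends to a truncated Barsotti--Tate group $\cN$ over $R$, of level $n$ and dimension $a$, such that:
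\begin{itemize}
\item[1.] $\cN$ and the closure of $\cG[p^n]_U$ in $A_R$ have a common open neighborhood of the zero section, compatibly with their identification over $U$;
\item[2.] the isomorphism $\DD(\cN)\cong\cH$ over $U_{\WW_n}$ extends to an isomorphism over the schematic closure of $U_{\WW_n}$ in ${\rm Spec}(R/p^n)$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that the image $x$ of the closed point is on the boundary. Over $\widehat\cO_{\oS,x}$ the scheme $A$ is described by a degenerating $1$-motive $M=[u\colon\Xi\to D]$; see \cite[Ch.~III]{FC}, \cite[\S1]{MP} and \cite[\S3.1]{A}. Here $\Xi$ is a lattice, $D$ is an extension of an abelian scheme $D^{\rm ab}$ by a torus, and $u$ is defined away from the boundary. There $A[p^n]=M[p^n]$ is an extension of $\Xi/p^n\Xi$ by $D[p^n]$. Over the whole base, $D[p^n]$ is the finite part of $A[p^n]$, an open and closed subgroup.

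The de Rham realization of $M$ depends only on $D$ and on the composite $\Xi\to D^{\rm ab}$, which extends across the boundary. This gives the canonical extension, functorially in $M$, with an exact sequence
\begin{equation}\label{eq:weight}
0\to{\rm Hom}(\Xi,\cO)\to{\rm H}^1_{\rm dR}(M)\to{\rm H}^1_{\rm dR}(D)\to0.
\end{equation}
Modulo $p^n$ and away from the boundary, it is functorially $\DD(M[p^n])$; see \cite{AB}.

The submodule $T_pD\subset T_pA$ is the part fixed by the inertia groups of the boundary divisors through $x$, so it is stable under $e$. By Tate's theorem $e$ acts on $D[p^\infty]$. The image differs from $\cG$, away from the boundary, by an \'etale quotient, so it has dimension $a$.

Now pull back to $R$. By normality $M[p^n]$ is split over $U$, so $u=p^nu'$ for some $u'\colon\Xi\to D(U)$. The projection of $u'$ to $D^{\rm ab}$ extends over $R$, again by normality. Consider the morphism $(p^n,{\rm id})\colon M\to[u'\colon\Xi\to D]$. On $p^n$-torsion it gives a retraction $M[p^n]\to D[p^n]$. This identifies $A[p^n]_U$ with the restriction of
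$$\cN':=D[p^n]\times\Xi/p^n\Xi.$$
On de Rham realizations it splits (\ref{eq:weight}) over all of $R/p^n$. By functoriality, the resulting isomorphism $\DD(\cN')\cong{\rm H}^1_{\rm dR}$ over $R/p^n$ extends the natural one over $U_{\WW_n}$.

The idempotent $e$ extends to $\cN'$. It is already defined on $D[p^n]$, and it sends each element of $\Xi/p^n\Xi$ to a $U$-point of a finite $R$-scheme, which extends to $R$. Put $\cN:=e\cN'$. For (1) use the neighborhood $eD[p^n]$. For (2), the isomorphism above commutes with $e$ over $U_{\WW_n}$, hence over its schematic closure.
\end{proof}

\section{Isomorphisms of truncated $p$-divisible groups}\label{sec:isom}

Fix $S_1$ and $S_2$ of the same type, and fix $m$. In this section and the next, $n$ is a positive multiple of $m$. We now write $A=A_1\times A_2$. Line bundles are written additively and pull-backs are omitted. Let $\omega_i$ be the determinant of the Hodge bundle of $A_i$, and put $\omega=\omega_1+\omega_2$.

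We use two facts about Hodge bundles; see \cite[IX.2.1, XI.4.5]{MB} and \cite[\S V.2]{FC}. For a generically abelian semiabelian scheme over a normal excellent base, the determinant of the Hodge bundle is semiample. For an abelian scheme over a complete curve, it has degree zero only if the family is isotrivial.

\subsection{The gluing construction}

The scheme $I_n:={\rm Isom}(\cG_1[p^n],\cG_2[p^n])$ is affine and of finite type over $S_1\times S_2$. In its generic fiber, the isomorphisms respecting the \'etale tensors modulo $p^n$ form an open and closed subscheme. It is finite \'etale of degree $|H(\ZZ/p^n)|$ over $(S_1\times S_2)[1/p]$. Let $Z_n\subset I_n$ be its schematic closure and let $\gamma$ be the universal isomorphism. Over $Z_n$ we have the finite flat subgroup
$$C_n:=\{(x,-\gamma x)\}\subset\cG_1[p^n]\times\cG_2[p^n]\subset A.$$

Choose a reduced projective scheme $\oZ_n$ over $\oS_1\times\oS_2$ containing $Z_n$ as a dense open subscheme. After a blow-up away from $Z_n$, the closure of $C_n$ in $A$ is flat over $\oZ_n$ \cite[Thm.~5.2.2]{RG}. It is then a quasi-finite subgroup, still denoted $C_n$. The quotient $A/C_n$ is a smooth group space, and it is a semiabelian scheme over any normal base \cite[IV.7.1.2]{MB}. Let $\beta_n$ be the determinant of its Hodge bundle.

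The isogeny $A\to A/C_n$ gives a map $\beta_n\to\omega$. Its divisor $E_n$ is defined by the Fitting ideal of the module of invariant differentials of $C_n$. Put
$$\delta_n:=na\cdot{\rm div}(p)-E_n,\qquad\text{so that}\qquad\beta_n\cong\omega+\delta_n.$$
The Cartier divisor $\delta_n$ is zero on the generic fiber. It is also zero on $Z_n$, where $C_n\cong\cG_1[p^n]$.

In order to apply Lemma \ref{lemma:boundary} we add level structures. Consider the finite \'etale cover of $Z_n[1/p]$ classifying the bases of $A[p^n]$, and let $b_n$ be its degree. For $n=m$, let $Y_m$ be the normalization of $\oZ_m$ in this cover. In general the cover maps to $\oZ_n\times Y_m$, and we let $Y_n$ be the normalization in it of the closure of its image. Then $Y_n$ is normal, projective and flat over $\WW$, of relative dimension $2d$. The map $Y_n\to Y_m$ is generically finite of constant degree
\begin{equation}\label{eq:degree}
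(b_n/b_m)\,p^{(n-m)\dim H}\leq b_n\,p^{n\dim H}.
\end{equation}
Let $Y_n^\circ\subset Y_n$ be the inverse image of $Z_n$. It maps to $Y_m^\circ$.

\subsection{The divisors $\delta_n$}

For a finite flat commutative group scheme $C$ over a discrete valuation ring of mixed characteristic, let $\deg C$ be the valuation of the Fitting ideal of its invariant differentials, with $p$ of valuation $1$. We recall the following from \cite[\S3]{F}. The degree is additive in exact sequences. A truncated Barsotti--Tate group of level $j$ and dimension $a$ has degree $ja$. If $C\to C'$ is an isomorphism on generic fibers, then $\deg C\leq\deg C'$, with equality only if the map is an isomorphism.

For a closed point $z$ of $Y_n$, put $R_z:=\widehat\cO_{Y_n,z}$. Let $\cN_1$ and $\cN_2$ be the groups over $R_z$ given by Lemma \ref{lemma:boundary}.

\begin{proposition}\label{prop:delta}
On $Y_n$ we have $\delta_n\geq(n/m)\,\delta_m\geq0$. If $z$ is not in the support of $\delta_n$, then $\gamma$ extends to an isomorphism $\cN_1\to\cN_2$ over $R_z$.
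\end{proposition}

\begin{proof}
As $R_z$ is normal, both assertions can be checked at its primes $\mathfrak p$ of height one. They are clear if $p\notin\mathfrak p$, so assume $p\in\mathfrak p$. For $j\leq n$, let $D_j$ be the closure, in $\cN_1\times\cN_2$ over $(R_z)_{\mathfrak p}$, of the $p^j$-torsion of the generic fiber of $C_n$. Put $\epsilon_j:=ja-\deg D_j$.

For $j=m$ and $j=n$, the pull-back of $C_j$ is flat, so it is the closure of its generic fiber. By Lemma \ref{lemma:boundary}(1) it has the same invariant differentials as $D_j$. Hence $\delta_j$ has valuation $\epsilon_j$ at $\mathfrak p$.

The projections $D_j\to\cN_i[p^j]$ are generic isomorphisms. So $\epsilon_j\geq0$, and both projections are isomorphisms if $\epsilon_j=0$. For $j=n$ this proves the second assertion. For $j+l\leq n$, multiplication by $p^j$ is a generic isomorphism $D_{j+l}/D_j\to D_l$. Thus $\epsilon_{j+l}\geq\epsilon_j+\epsilon_l$, which gives $\epsilon_n\geq(n/m)\epsilon_m$.
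\end{proof}

\subsection{The isomorphism of torsors}

\begin{lemma}\label{lemma:tensors}
At every $\cO_K$-point of $Z_n$, the isomorphism $\DD(\gamma)\colon\cH_2/p^n\to\cH_1/p^n$ respects the de Rham tensors. At every $k$-point of $Z_n$, $\gamma$ respects the crystalline tensors modulo $p$.
\end{lemma}

\begin{proof}
By flatness every $k$-point lifts to some $\cO_K$-point, so it suffices to prove the first claim.

Let $\mathfrak S=\WW[[u]]$ and let $\mathfrak M$ be Kisin's tensor functor from lattices in crystalline representations to finite free $\mathfrak S$-modules. For a $p$-divisible group $\cB$ over $\cO_K$ put $\mathfrak M(\cB):=\mathfrak M(T_p\cB^\vee)$. There are functorial isomorphisms
\begin{equation}\label{eq:kisin}
\mathfrak M(\cB)\otimes\cO_{\widehat{\mathcal E^{\rm ur}}}\cong T_p\cB^\vee\otimes\cO_{\widehat{\mathcal E^{\rm ur}}},\qquad\varphi^*\mathfrak M(\cB)\otimes_{\mathfrak S}\cO_K\cong\DD(\cB)(\cO_K),
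\end{equation}
and the map $\mathfrak S/p^n\to\cO_{\widehat{\mathcal E^{\rm ur}}}/p^n$ is injective. The \'etale tensors of $\cG_i$ define tensors of $\mathfrak M(\cG_i)$, which (\ref{eq:kisin}) carries to the \'etale and to the de Rham tensors. See \cite[\S1.1]{K2} and \cite[\S3.3]{KP}.

Take $\cB=(\cG_1\times\cG_2)/C_n$. Both maps $\cG_i\to\cB$ are closed immersions. The map $\cG_1\to\cB/\cG_2$ is an isogeny with kernel $\cG_1[p^n]$, and symmetrically. Let $\Phi$ be one of the functors $T_p(-)^\vee$, $\DD(-)(\cO_K)$ and $\mathfrak M$. The first two are exact, and so is the third, by (\ref{eq:kisin}) and Nakayama's lemma. Hence $\Phi(\cB)\subset\Phi(\cG_1)\oplus\Phi(\cG_2)$ projects onto each factor and meets it in $p^n\Phi(\cG_i)$. It is therefore the inverse image of the graph of an isomorphism
$$\theta_\Phi\colon\Phi(\cG_2)/p^n\to\Phi(\cG_1)/p^n.$$
For the first two functors $\theta_\Phi$ is induced by $\gamma$, since $(x,0)=(0,\gamma x)$ in $\cB$ for $x\in\cG_1[p^n]$. By functoriality the three maps $\theta_\Phi$ are compatible with (\ref{eq:kisin}). As $\gamma$ respects the \'etale tensors, the injectivity above shows that $\theta_{\mathfrak M}$ respects the tensors. Hence so does $\DD(\gamma)$.
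\end{proof}

Let $Y$ be the schematic closure of $Y_m^\circ\otimes\WW_m$ in $Y_m\otimes\WW_m$, and put $\Delta:=\delta_m|_Y$. A local equation of $\Delta$ is a unit on a schematically dense open subscheme. So $\Delta$ is an effective Cartier divisor.

\begin{proposition}\label{prop:theta}
The map $\DD(\gamma)$ extends to an isomorphism $\cH_2\to\cH_1$ over $Y\setminus\Delta$ that respects the Hodge filtrations and the tensors. It thus defines an isomorphism $\theta$ between $\cP_1$ and $\cP_2$ over $Y\setminus\Delta$.
\end{proposition}

\begin{proof}
Over $Y_m^\circ\otimes\WW_m$ the filtrations are respected by functoriality. So are the tensors, by Lemma \ref{lemma:tensors}, because a local function $f$ on $Y_m$ that is divisible by $p^m$ at all $\cO_K$-points is divisible by $p^m$. Otherwise, by normality, $f/p^m$ would have a pole along a component of the special fiber. An $\cO_K$-point through a general point of that component would give a contradiction.

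Let $z$ be a closed point of $Y\setminus\Delta$. By Proposition \ref{prop:delta} and Lemma \ref{lemma:boundary}(2), $\DD(\gamma)$ and its inverse extend over $\widehat\cO_{Y,z}$. By faithful flatness they extend over $\cO_{Y,z}$. The extension respects filtrations and tensors by schematic density.
\end{proof}

\section{Proof of Theorem \ref{thm:corr}}

\subsection{A lower bound}

The special fiber of $Z_n$ has pure dimension $2d$. Let $Z_n^+$ be the closure in $\oZ_n$ of its fundamental cycle. The bundles $\beta_n$ and $\omega_i$ are semiample on $Y_n$, hence nef on the special fiber of $\oZ_n$.

\begin{proposition}\label{prop:lower}
There is a $c_1>0$ such that $(\beta_n^d\cdot\omega_1^d\cdot Z_n^+)\geq c_1\,p^{n\dim H}$ for all large $n$.
\end{proposition}

Fix minimal points $x_1$, $x_2$ and the set $\Theta$ as in Proposition \ref{prop:minimal}. We need a form of Vasiu's boundedness principle \cite{Va}.

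\begin{lemma}\label{lemma:rigid}
There is an $n_0$ such that, for $n>n_0$, the homomorphisms $\cG_{1,x_1}[p^n]\to\cG_{2,x_2}[p^n]$ over $k$ have only finitely many restrictions to the $p^{n-n_0}$-torsion.
\end{lemma}

\begin{proof}
Let $E$ be the module of $\WW$-linear maps between the two Dieudonn\'e modules. Put $\varphi(f)=FfF^{-1}$ for $f\in E[1/p]$. As $k$ is algebraically closed, $1-\varphi$ is surjective on the $\QQ_p$-Banach space $E[1/p]$. By the open mapping theorem, $p^{n_0-1}E\subset(1-\varphi)E$ for some $n_0\geq 1$. If $f\in E$ commutes with $F$ modulo $p^n$, then $(1-\varphi)f\in p^{n-1}E$. So $f$ is congruent modulo $p^{n-n_0}$ to an element of $E^{\varphi=1}$, which is a finitely generated $\ZZ_p$-module.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Choose a morphism ${\rm Spec}(k[[z]])\to S_{1,k}$ that sends the closed point to $x_1$ and the generic point to the generic point. It suffices to send local coordinates to algebraically independent power series without constant term. The fiber of $Z_n$ over $k((z))$ has pure dimension $d$, if it is non-empty. Let $T$ be its schematic closure in $\oZ_n\times_{\oS_1}{\rm Spec}(k[[z]])$. Then $T$ is flat and projective over $k[[z]]$, so its special fiber $T_0$ also has pure dimension $d$. By the projection formula and flatness,
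$$(\beta_n^d\cdot\omega_1^d\cdot Z_n^+)=(\omega_1^d\cdot\oS_{1,k})\,(\beta_n^d\cdot T_0).$$
The first factor is a positive integer. As $\beta_n$ is nef, it suffices to find a positive constant times $p^{n\dim H}$ irreducible components $V$ of $T_0$ with $(\beta_n^d\cdot V)>0$.

\smallskip
\emph{Step 1: $T_0$ contains the point $(x_1,x_2,\gamma\bmod p^n)$ for every $\gamma\in\Theta$.} Proposition \ref{prop:minimal}(2) gives a morphism ${\rm Spec}(\widehat\cO_{S_1,x_1})\to I_n$ over $S_1$. At a $\WW$-point of the source, the lift of $\gamma$ respects the \'etale tensors, by the crystalline comparison isomorphism. The source is flat over $\WW$ with connected generic fiber, so the morphism factors through $Z_n$. Restricting it to $k[[z]]$ gives a section of $T$ through the required point.

\smallskip
\emph{Step 2: these points lie on many components.} Let $V$ be a component of $T_0$ through one of them and put $V^\circ=V\cap Z_n$. By Lemma \ref{lemma:tensors}, the image in $S_2$ of any $k$-point of $V^\circ$ is minimal. There are finitely many minimal points, so this image is $x_2$. Thus $V^\circ$ is an irreducible subvariety of ${\rm Isom}(\cG_{1,x_1}[p^n],\cG_{2,x_2}[p^n])$. By Lemma \ref{lemma:rigid}, restriction to the $p^{n-n_0}$-torsion is constant on $V^\circ$. By Proposition \ref{prop:minimal}(1) we obtain at least $c\,p^{(n-n_0)\dim H}$ distinct components $V$.

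\smallskip
\emph{Step 3: each has positive degree.} Suppose $(\beta_n^d\cdot V)=0$. Since $\beta_n$ is semiample on a finite cover of $V$, there is a complete curve in $V$ that meets $V^\circ$ and on which $\beta_n$ has degree zero. Over a smooth finite cover of this curve, $A/C_n$ is a constant abelian scheme. So is $A$, because $V$ lies over $(x_1,x_2)$. By rigidity the isogeny $A\to A/C_n$ is constant, and so is its kernel. This is absurd, since a point of $V^\circ$ is determined by the graph $C_n$.
\end{proof}

\subsection{Conclusion}

Take $Y$, $\Delta$ and $\theta$ as in \S\ref{sec:isom}, and let $L$ be an ample line bundle on $Y_m$. Let $Y_n^+$ be the part of the cycle $[Y_{n,k}]$ carried by the components that meet $Y_n^\circ$. Its push-forward to $\oZ_n$ is $b_nZ_n^+$, so for large $n$
\begin{equation}\label{eq:lower}
(\omega_1^d\cdot\beta_n^d\cdot Y_n^+)\geq c_1b_n\,p^{n\dim H}.
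\end{equation}

No component of $Y_n^+$ lies in $\delta_n$, and $\beta_n$, $\omega$ and $L$ are nef. Proposition \ref{prop:delta} and the relation $\beta_n\cong\omega+\delta_n$ therefore give
\begin{align*}
\frac nm\,(\delta_m\cdot L^{d-1}\cdot\beta_n^d\cdot Y_n^+)&\leq(\delta_n\cdot L^{d-1}\cdot\beta_n^d\cdot Y_n^+)\\
&\leq(L^{d-1}\cdot\beta_n^{d+1}\cdot Y_n^+)\leq(L^{d-1}\cdot\beta_n^{d+1}\cdot Y_{n,k}).
\end{align*}
The last number can be computed on the generic fiber, where $\beta_n\cong\omega$. There all the bundles come from $Y_m$. By (\ref{eq:degree}), with $c_2=(L^{d-1}\cdot\omega^{d+1}\cdot Y_m[1/p])$, we get
\begin{equation}\label{eq:upper}
(\delta_m\cdot L^{d-1}\cdot\beta_n^d\cdot Y_n^+)\leq\frac mn\,c_2b_n\,p^{n\dim H}.
\end{equation}

Intersect $Y_n^+$ with $d$ general members of a base point free multiple of $\beta_n$. The result is an effective $d$-cycle all of whose components meet $Y_n^\circ$. Push it forward to $Y_m$. Each component of the image meets $Y_m^\circ$, so it contributes non-negatively to (\ref{eq:lower}) and to (\ref{eq:upper}). Hence some component $\Gamma_0$ satisfies $(\omega_1^d\cdot\Gamma_0)>0$ and
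$$(\delta_m\cdot L^{d-1}\cdot\Gamma_0)\leq\frac{mc_2}{nc_1}\,(\omega_1^d\cdot\Gamma_0)=\frac{mc_2}{nc_1}\,(\omega_1^d\cdot\oS_{1,k})\deg(\Gamma_0/\oS_{1,k}).$$
For $n$ large, $\Gamma_0$ satisfies (b).

It remains to thicken $\Gamma_0$. Let $R$ be the local ring of $Y_m$ at the generic point of $\Gamma_0$. As $R$ is flat over $\WW$, it has a prime $\mathfrak q$ with $p\notin\mathfrak q$ and $\dim R/\mathfrak q=1$. The ring $R/(\mathfrak q,p^m)$ is artinian and flat over $\WW_m$. The schematic image $\Gamma$ of its spectrum lies in $Y$ and satisfies (a). The cycle of $\Gamma_k$ is a multiple of $\Gamma_0$, so (b) still holds. \qed

\section{Proof of Theorem \ref{thm:main}}

\subsection{The setup}

Take $Y$, $L$, $\Delta$ and $\theta$ from Theorem \ref{thm:corr}, and let $\Gamma$ be given for a small $\varepsilon$. Put $\nu_i=\deg(\Gamma_k/\oS_{i,k})$ and $v_i=v(S_i)$. Let $\rho$ have degree $\leq t$ and rank $r$, and let $\cV_1$, $\cV_2$ be the two associated bundles. The letter $c$ denotes constants independent of $\varepsilon$, $\Gamma$, $\rho$ and $t$. We let $t$ be large in terms of $\Gamma$.

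We compare both varieties with $\Gamma$. The method follows the pull-back and continuity properties of A.~K\"uronya's asymptotic cohomological functions \cite{Ku}. The uniformity in $\rho$ comes from Lemma \ref{lemma:bound}.

\subsection{Reduction steps}

\begin{lemma}\label{lemma:degrees}
We have $|\nu_1v_1-\nu_2v_2|\leq c\,\varepsilon\nu_1$. In particular $\nu_2>0$ for small $\varepsilon$.
\end{lemma}

\begin{proof}
Let $\kappa_i$ be the line bundle attached to $\det({\rm Lie}\,H/{\rm Lie}\,P)^\vee$. On the generic fiber it is the logarithmic canonical bundle \cite{Mu}, so $(\kappa_i^d\cdot\Gamma_k)=d!\,\nu_iv_i$. Through $\theta$, the difference $\kappa_1-\kappa_2$ is represented on $Y$ by a Cartier divisor $F$ with $-c\Delta\leq F\leq c\Delta$. Thus
$$d!\,(\nu_1v_1-\nu_2v_2)=\sum_{j=0}^{d-1}(\kappa_1^j\cdot\kappa_2^{d-1-j}\cdot F\cdot\Gamma_k).$$
Writing each $\kappa_i$ as a difference of ample classes, we see that $|(\kappa_1^j\cdot\kappa_2^{d-1-j}\cdot D)|\leq c\,(L^{d-1}\cdot D)$ for every subvariety $D\subset Y$ of dimension $d-1$. So the sum has absolute value at most $c\,(\Delta\cdot L^{d-1}\cdot\Gamma_k)$.
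\end{proof}

\begin{lemma}\label{lemma:pullback}
For small $\varepsilon$ we have $h^q(\Gamma,\cV_i)=\nu_i\,h^q(S_i,\rho)+O_\Gamma(rt^{d-1})$.
\end{lemma}

\begin{proof}
The map $f\colon\Gamma\to\oS_{i,\WW_m}$ is proper and generically finite. The local ring of the target at its generic point is artinian, with maximal ideal $(p)$. A finite module over it that is flat over $\WW_m$ is free. So $f_*\cO_\Gamma$ is generically free of rank $\nu_i$. Hence some coherent sheaf maps to $f_*\cO_\Gamma$ and to $\cO^{\nu_i}$ by generic isomorphisms. The kernels and cokernels of these maps, and the sheaves ${\rm R}^jf_*\cO_\Gamma$ for $j>0$, have supports of dimension $<d$. Apply Lemma \ref{lemma:bound} to them, and conclude by the projection formula and the Leray spectral sequence.
\end{proof}

\begin{lemma}\label{lemma:compare}
We have $|h^q(\Gamma,\cV_1)-h^q(\Gamma,\cV_2)|\leq c\,\varepsilon\nu_1rt^d$.
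\end{lemma}

\begin{proof}
On an \'etale cover of $Y$ trivializing both torsors, $\theta$ and $\theta^{-1}$ are matrices with poles along $\Delta$ of order at most some integer $s\geq1$. As $\rho$ has degree $\leq t$, they induce maps
$$\cV_1\to\cV_2(st\Delta)\to\cV_1(2st\Delta),$$
whose composite is the natural inclusion. Restrict these maps to $\Gamma$, on which $\Delta$ is still a Cartier divisor by (a).

For $0\leq j\leq2st$, the bundle $\cV_i(j\Delta)$ is attached to a fixed torsor under $P\times\GG_m$ on $Y$ and to a representation of degree $\leq(2s+1)t$. The sheaf $\cO_{\Gamma\cap\Delta}$ is either zero, or of dimension $d-1$ and degree $m(\Delta\cdot L^{d-1}\cdot\Gamma_k)\leq m\varepsilon\nu_1$. By Lemma \ref{lemma:bound}, each cohomology group of $\cV_i(j\Delta)|_{\Gamma\cap\Delta}$ has length at most $c\,\varepsilon\nu_1rt^{d-1}$.

Summing over $j$, we find that the maps ${\rm H}^q(\Gamma,\cV_i)\to{\rm H}^q(\Gamma,\cV_i(j\Delta))$ have kernel and cokernel of length at most $\eta:=c\,\varepsilon\nu_1rt^d$. The factorization above gives
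$$h^q(\Gamma,\cV_1)-\eta\leq h^q\bigl(\Gamma,\cV_2(st\Delta)\bigr)\leq h^q(\Gamma,\cV_2)+\eta.$$
The same holds with $\cV_1$ and $\cV_2$ exchanged.
\end{proof}

\subsection{Conclusion}

Put $h_i=h^q(S_i,\rho)$. For large $t$, Lemmas \ref{lemma:pullback} and \ref{lemma:compare} give $|\nu_1h_1-\nu_2h_2|\leq c\,\varepsilon\nu_1rt^d$, and Lemma \ref{lemma:bound} gives $h_2\leq c\,rt^d$. Now
$$\frac{h_1}{v_1}-\frac{h_2}{v_2}=\frac{\nu_1h_1-\nu_2h_2}{\nu_1v_1}+h_2\,\frac{\nu_2v_2-\nu_1v_1}{\nu_1v_1v_2}.$$
By Lemma \ref{lemma:degrees} this has absolute value at most $c\,\varepsilon rt^d$. As $\varepsilon$ is arbitrary, Theorem \ref{thm:main} follows. \qed

\begin{proof}[Proof of Corollary \ref{cor:forms}]
The module $V(\lambda)={\rm Ind}_B^P\lambda$ is zero unless $\lambda$ is dominant for the Levi quotient of $P$. It is free over $\WW$, commutes with base change, and has rank $O(\|\lambda\|^{N-d})$ by Weyl's formula. A dominant $\lambda$ is a sum of $O(\|\lambda\|)$ weights taken from a fixed finite set of dominant weights. The products $V(\lambda')\otimes V(\lambda'')\to V(\lambda'+\lambda'')$ are surjective for dominant weights \cite[II.14.20]{J}. So $V(\lambda)$ has degree $O(\|\lambda\|)$, and Theorem \ref{thm:main} gives the required estimate for each of the lengths $l^q_m:=h^q(S,V(\lambda)\otimes\WW_m)$. The case $m=1$ is the first claim.

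Let $\tau_j^q$ be the number of factors $\WW_j$ in ${\rm H}^q(\oS,\cV(\lambda))$ and put $l_0^q=0$. The universal coefficient sequence gives
$$2l_j^q-l_{j-1}^q-l_{j+1}^q=\tau_j^q+\tau_j^{q+1}.$$
As $\tau_j^0=0$, the second claim follows by induction on $q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:product}]
Apply Theorem \ref{thm:main} to $S$ and $S_1\times\cdots\times S_r$. Then use the K\"unneth formula and the equality $v(S_1\times\cdots\times S_r)=\prod_iv(S_i)$.
\end{proof}

\section{Appendix I: a uniform bound for cohomology}

Let $Y$ be a projective $\WW_m$-scheme with an ample line bundle $L$. For a coherent sheaf $\cF$, write $\dim\cF$ for the dimension of its support and $\deg\cF=(L^{\dim\cF}\cdot[\cF])$. Let $Q$ be a parabolic subgroup of a reductive group over $\WW_m$, embedded in a general linear group, and let $\cQ$ be a $Q$-torsor on $Y$.

\begin{lemma}\label{lemma:bound}
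There is a constant $c$, independent of $\cF$, with the following property. For every coherent $\cF$, all $t$ large in terms of $\cF$, all representations $\rho$ of $Q$ of degree $\leq t$ and all $q$,
$$h^q\bigl(Y,\cF\otimes\cV(\rho)\bigr)\leq c\,\rk(\rho)\deg(\cF)\,t^{\dim\cF}.$$
\end{lemma}

\begin{proof}
Put $\cV=\cV(\rho)$ and $r=\rk\rho$.

\smallskip
\emph{Step 1: local trivializations.} Let $Q_0\subset Q$ be a Borel subgroup. Over the local ring of $Y$ at a closed point, $\cQ/Q_0$ is smooth and projective. Hypersurfaces forming a regular sequence on its closed fiber cut out a finite flat cover. Over this semilocal cover the torsor reduces to the split solvable group $Q_0$, so it is trivial. Spread this out, and let $\cO(1)$ be a suitable power of $L$. We obtain sections $x_0,\ldots,x_s$ of $\cO(1)$, without common zeros, such that $\cQ$ is trivialized by a finite free cover $\pi_j$ of each affine open $U_j=\{x_j\neq0\}$.

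\smallskip
\emph{Step 2: factorization through free modules.} Fix a basis of $\pi_{j*}\cO$ and a linear retraction $\pi_{j*}\cO\to\cO$. Over $U_j$ we get maps $\cV\to\pi_{j*}\pi_j^*\cV\cong\cO^{r\deg\pi_j}\to\cV$ whose composite is the identity. Pass to a fixed affine \'etale cover of $Y$ that trivializes $\cQ$. The entries of these maps become polynomials of degree $\leq t+1$ in finitely many fixed functions, regular away from $x_j=0$. So they have poles of order $O(t)$. The $x_j$-power torsion in the structure sheaves of the cover and of its self-product is killed by a fixed power of $x_j$. Hence there are integers $l=c't$ and $r'\leq c'r$, with $c'$ constant, such that each map $x_j^{2l}$ factors on $Y$ as
$$\cV\to\cO(l)^{r'}\to\cV(2l).$$

\smallskip
\emph{Step 3: dimension shifting.} Let $\cK$ be the cokernel of $(x_j^{2l})_j\colon\cO\to\cO(2l)^{s+1}$. It is locally free. Put $\cF_b=\cF\otimes\cK^{\otimes b}$, so that we have exact sequences
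\begin{equation}\label{eq:koszul}
0\to\cF_b\to\cF_b(2l)^{s+1}\to\cF_{b+1}\to0.
\end{equation}
For large $t$, the sheaves $\cF(i)$ with $i\geq l$ have no higher cohomology. By induction on $b$ the same holds for $\cF_b(i)$, and $h^0(\cF_b(l))\leq(s+1)^bh^0(\cF((2b+1)l))$.

Tensor (\ref{eq:koszul}) with $\cV$. By Step 2 the first map factors through $\cF_b(l)^{(s+1)r'}$, so it is zero on higher cohomology. It follows that
\begin{align*}
h^q(\cF\otimes\cV)&\leq h^{q-1}(\cF_1\otimes\cV)\leq\cdots\leq h^0(\cF_q\otimes\cV)\\
&\leq(s+1)r'\,h^0(\cF_q(l))\leq(s+1)^{q+1}r'\,h^0\bigl(\cF((2q+1)l)\bigr).
\end{align*}
Only $q\leq\dim Y$ matters. For large $t$ the last $h^0$ is at most twice the leading term of the Hilbert polynomial of $\cF$, which proves the bound.
\end{proof}

\section{Appendix II: the stack of zips does not suffice}

Let $S$ be a Hilbert modular surface with $p$ inert, and take $\Lambda=V$. On $\oS_k$ the bundle $\cH$ is the sum of two bundles $\mathcal E_i$, for $i\in\ZZ/2\ZZ$, where $\mathcal E_i$ is an extension of $\ell_i^{-1}$ by a line bundle $\ell_i$.

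Let $\mathcal T$ be the stack of pairs of line bundles $(\ell_1,\ell_2)$ with surjections $\ell_i\oplus\ell_i^{-1}\to\ell_{i+1}^p$. These are the $H$-zips with trivialized similitude character and with a splitting of the Hodge filtration. So $\mathcal T$ is smooth and surjective over the stack of $H$-zips. It is the quotient of $(\mathbb A^2\setminus0)^2$ by $\GG_m^2$, acting with weights $(p,\pm1)$ and $(\pm1,p)$. These lie in an open half plane and the ray through $(1,1)$ separates the two pairs. Hence $\mathcal T$ is a smooth proper Deligne--Mumford stack of dimension $2$.

\begin{proposition}
The conclusion of Theorem \ref{thm:main} fails for $S$ and $\mathcal T$, whatever positive number is used for $v(\mathcal T)$.
\end{proposition}

\begin{proof}
For $t=p^s$, let $\rho_t$ be the representation whose bundle is the $s$-th Frobenius pull-back of $\mathcal E_1\otimes\ell_1^{2p}\ell_2^2$. It has rank $2$ and degree $O(t)$. On $\mathcal T$ it gives the same bundle as its semisimplification $\rho_t^{\rm ss}$. So it suffices to show that $h^0(S,\rho_t^{\rm ss})-h^0(S,\rho_t)$ is not $o(t^2)$. This difference is the rank of the connecting map
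$$\partial\colon{\rm H}^0(M^t)\to{\rm H}^1(M'^t),\qquad M=\ell_1^{2p-1}\ell_2^2,\quad M'=\ell_1^{2p+1}\ell_2^2.$$

We use two facts from \cite{AG}. The bundle $\ell_1^x\ell_2^y$ is nef if $px\geq y$ and $py\geq x$. The divisor $D$ of the partial Hasse invariant in $\ell_1^p\ell_2^{-1}$ is a non-empty disjoint union of projective lines in $S_k$, on which $\ell_1$ and $\ell_2$ have degrees $-1$ and $p$.

On such a line $\mathcal E_1$ is $\cO^2$ or $\cO(1)\oplus\cO(-1)$. It has a connection, so its summands have degrees divisible by $p$, and it is trivial. Hence $\cV(\rho_t)$ is trivial on $D$. As $\cO(-D)$ has degree $2p$ on each line, ${\rm H}^1(tD,\cV(\rho_t))=0$. So the connecting map on the thickening $tD$ is onto ${\rm H}^1(tD,M'^t)$. This space has dimension at least
$$\sum_{0\leq j<t/2p}(t-2pj-1)=\frac{t^2}{4p}+O(t).$$
Finally $M(-D)=\ell_1^{p-1}\ell_2^3$ is nef, so the restriction ${\rm H}^0(M^t)\to{\rm H}^0(tD,M^t)$ has a cokernel of dimension $O(t)$. Therefore $\partial$ has rank at least $t^2/(4p)-O(t)$.
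\end{proof}

\end{document}
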